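\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\form}{\mathcal{E}}
\newcommand{\domain}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\scalar}[1]{\langle #1 \rangle}
\newcommand{\hs}[1]{\| #1 \|_{\mathrm{HS}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Sharp Lieb--Thirring inequality]{Sharp Lieb--Thirring inequality for the quasi-relativistic particle}
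\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\sloppy

\begin{abstract}
The Lieb--Thirring inequality for the quasi-relativistic Hamiltonian $(-\hbar^2 c^2 \Delta + m^2 c^4)^{1/2} + V(x)$ is proved with the sharp constant for all exponents $\gamma \ge 3$: in every dimension and for every potential, the sum of $(E - E_n)_+^\gamma$ over the energy levels $E_n$ does not exceed the classical phase space integral. The same is true for an arbitrary kinetic energy, in particular for every power of the Laplace operator, and in this generality the exponent $3$ is optimal. The proof rests on an extension of the Golden--Thompson inequality from the exponential function to functions with nonnegative fourth derivative.
\end{abstract}

\maketitle

%
%                            ---------- o ----------
%

\section{Introduction and statement of the results}

A spinless particle of mass $m \ge 0$, moving in $\R^d$ in a potential $V(x)$ at a speed comparable with the speed of light $c$, is often described by the \emph{quasi-relativistic Hamiltonian}
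\begin{equation}
\label{eq:h}
 H = H_0 + V(x) = \left(-\hbar^2 c^2 \Delta + m^2 c^4\right)^{1/2} + V(x) .
\end{equation}
The energies $E_1 \le E_2 \le \ldots$ of its stationary states are the \emph{energy levels} of the particle. They can be located precisely only for very special potentials. For the one-dimensional infinite square well of width $2a$, K.~Kaleta, M.~Kwa\'snicki and J.~Ma{\l}ecki~\cite{kkm13} proved that the levels are non-degenerate and that $E_n = (n \pi/2 - \pi/8) \hbar c / a + O(1/n)$; see~\cite{kkm16, kw26, z26} for later developments. These results depend on the potential being constant inside the well.

For a general potential one relies on the semiclassical rule, which assigns one state to each cell of volume $(2 \pi \hbar)^d$ in the phase space. A rigorous form of this rule is the \emph{Lieb--Thirring inequality}
\begin{equation}
\label{eq:lt}
 \sum_{n = 1}^\infty (E - E_n)_+^\gamma \le \frac{C}{(2 \pi \hbar)^d} \int_{\R^d} \int_{\R^d} \left(E - \sqrt{c^2 |p|^2 + m^2 c^4} - V(x)\right)_+^\gamma dx \, dp ,
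\end{equation}
with $C$ independent of $V$ and $E$. For the Hamiltonian~\eqref{eq:h}, bounds of this type go back to I.~Daubechies~\cite{d83}, and they are a basic tool in the theory of stability of relativistic matter~\cite{ls10}. We refer to~\cite{f18} for a survey, and to~\cite{fhjn21} for improved values of $C$. Weyl's law forces $C \ge 1$, and it is natural to ask: Is the semiclassical approximation itself an upper bound? Our main result says that it is, as soon as $\gamma \ge 3$.

\begin{theorem}
\label{th1}
Let $d \ge 1$, $m \ge 0$ and $\gamma \ge 3$. Then~\eqref{eq:lt} holds with $C = 1$ for every Borel potential $V : \R^d \to (-\infty, \infty]$ and every $E \in \R$. No smaller constant is admissible.
\end{theorem}

To the best of our knowledge, the optimal constant in~\eqref{eq:lt} has not been found before for any $d$ and $\gamma$. The closest earlier results are the following. For the \emph{non-relativistic} Hamiltonian $-\Delta + V(x)$ one has $C = 1$ when $\gamma \ge 3/2$. This is due to E.~H.~Lieb, W.~Thirring and M.~Aizenman~\cite{al78, lt76} for $d = 1$, and to A.~Laptev and T.~Weidl~\cite{lw00} for all $d$; see also~\cite{bl00, s10}. The proofs use trace formulae of one-dimensional scattering theory, factorization or commutator identities, and they are tied to the quadratic form of the kinetic energy. From the result of~\cite{lw00}, R.~L.~Frank and A.~Laptev~\cite{fl08} derived a sharp bound for surface potentials, which amounts to a bound for the number of negative levels of~\eqref{eq:h} averaged over the mass $m$. For a particle in a box, that is, for $V$ equal to $0$ in a domain and to $\infty$ outside, \eqref{eq:lt} holds with $C = 1$ for $\gamma \ge 1$ by the argument of F.~A.~Berezin~\cite{b72}; see~\cite{hy09, l97}. Finally, if the power function is replaced by the exponential, then the semiclassical bound holds for all potentials by the inequality of S.~Golden, K.~Symanzik and C.~J.~Thompson~\cite{g65, s65, t65}. This corresponds to $\gamma = \infty$.

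It turns out that the form of the kinetic energy plays no role in Theorem~\ref{th1}. From now on we use units in which $\hbar = c = 1$. A function $f$ is said to be \emph{admissible} if
\begin{equation}
\label{eq:adm}
 f(\lambda) = \int_\R (t - \lambda)_+^3 \, \nu(dt) , \qquad \lambda \in [-\infty, \infty] ,
\end{equation}
for a nonnegative $\sigma$-finite Borel measure $\nu$. The functions $(E - \lambda)_+^\gamma$ with $\gamma \ge 3$ and $e^{-\beta \lambda}$ with $\beta > 0$ are admissible.

\begin{theorem}
\label{th2}
Let $T, V : \R^d \to (-\infty, \infty]$ be Borel functions, and let $E_n$ be the energy levels of $T(-i \nabla) + V(x)$. Then for every admissible $f$,
\begin{equation}
\label{eq:main}
 \sum_{n = 1}^\infty f(E_n) \le \frac{1}{(2 \pi)^d} \int_{\R^d} \int_{\R^d} f(T(\xi) + V(x)) \, dx \, d\xi .
\end{equation}
\end{theorem}

Here the energy levels are defined by the min-max formula (see Preliminaries), so that no regularity of $T$ or $V$ is needed.

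\begin{remark}
\label{rem:cases}
We list three special cases.
\begin{enumerate}
\item
For every $\alpha > 0$ and $\gamma \ge 3$, the energy levels of $(-\Delta)^{\alpha/2} + V(x)$ satisfy
\begin{equation}
\label{eq:frac}
 \sum_{n = 1}^\infty (E_n)_-^\gamma \le \frac{\Gamma(\gamma + 1) \, \Gamma(1 + d/\alpha)}{(4 \pi)^{d/2} \, \Gamma(1 + d/2) \, \Gamma(\gamma + 1 + d/\alpha)} \int_{\R^d} V_-(x)^{\gamma + d/\alpha} dx ,
\end{equation}
and the constant is optimal. This covers all fractional and polyharmonic operators. For the massless particle in $\R^3$ we get $\sum_n (E_n)_-^3 \le (120 \pi^2)^{-1} \int V_-^6$.
\item
Since $T$ need not be radial, Theorem~\ref{th2} applies to systems of quasi-relativistic particles with arbitrary masses and arbitrary interaction potentials.
\item
For $f(\lambda) = e^{-\beta \lambda}$, formula~\eqref{eq:main} is the Golden--Symanzik--Thompson bound for the partition function.
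\end{enumerate}
\end{remark}

The next result shows that the exponent $3$ is the exact threshold for Theorem~\ref{th2}. This is so even within the class of kinetic energies considered in~\cite{kkm16, kw26}, namely the operator monotone functions of $-\Delta$.

\begin{proposition}
\label{prop:small}
Let $d = 1$.
\begin{enumerate}
\item[(a)]
If $T(\xi) = \xi^2 / (1 + \xi^2)$ and $0 < \gamma < 3$, then~\eqref{eq:main} with $f(\lambda) = (E - \lambda)_+^\gamma$ fails for some bounded $V$ and some $E \le 0$.
\item[(b)]
If $m \ge 0$ and $0 < \gamma < 2$, then~\eqref{eq:lt} with $C = 1$ fails for some bounded $V$ and some $E \le 0$.
\end{enumerate}
\end{proposition}

Thus, for the one-dimensional quasi-relativistic particle, the least exponent for which $C = 1$ lies between $2$ and $3$. We do not determine it. Neither do we find the optimal constant in~\eqref{eq:lt} for any $\gamma < 3$, including the case $\gamma = 1$ used in~\cite{ls10}.

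When the particle is confined by walls, plane waves in~\eqref{eq:main} can be replaced by the eigenfunctions of the confined problem. Let $d = 1$ and $m = 1$. We denote by $F_\mu(x) = \sin(\mu x + \vartheta_\mu) - G_\mu(x)$ the generalized eigenfunctions for a single infinite wall at $0$, found in~\cite{k11, kmr13}. By $E_j^0$ and $\Phi_j$ we denote the energy levels and the normalized real eigenfunctions for the infinite square well $(-a, a)$, studied in~\cite{kkm13}.

\begin{proposition}
\label{prop:wall}
Let $f$ be admissible, and let $E_n$ be the energy levels of~\eqref{eq:h}. If $V = \infty$ on $(-\infty, 0]$, then
\[
 \sum_{n = 1}^\infty f(E_n) \le \frac{2}{\pi} \int_0^\infty \int_0^\infty f\bigl(\sqrt{\mu^2 + 1} + V(x)\bigr) (F_\mu(x))^2 \, dx \, d\mu .
\]
If $V = \infty$ outside $(-a, a)$, then
\[
 \sum_{n = 1}^\infty f(E_n) \le \sum_{j = 1}^\infty \int_{-a}^a f\bigl(E_j^0 + V(x)\bigr) (\Phi_j(x))^2 \, dx ,
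\]
with equality when $V$ is constant in $(-a, a)$.
\end{proposition}

Our last result is the dual form of Theorem~\ref{th2}. A \emph{mixed state} is an operator $S = \sum_j p_j \scalar{u_j, \cdot} u_j$, where $u_j$ are orthonormal in $L^2(\R^d)$, $p_j \ge 0$ and $\sum_j p_j = 1$. Its position and momentum densities are $\rho = \sum_j p_j |u_j|^2$ and $\sigma = \sum_j p_j |\hat{u}_j|^2$. The Wigner function of $S$ has marginals $\rho$ and $\sigma$, but it may change sign. The Husimi function is nonnegative and its $L^q$ norms are bounded by the Schatten norms of $S$, but its marginals are smeared. For $q \le 3/2$ all three properties can be had at once.

\begin{theorem}
\label{th3}
Let $1 < q \le 3/2$. For every mixed state $S$ there is a function $W \ge 0$ on $\R^d \times \R^d$ such that, almost everywhere,
\[
 \int_{\R^d} W(x, \xi) \, \frac{d\xi}{(2 \pi)^d} = \rho(x) , \qquad \int_{\R^d} W(x, \xi) \, \frac{dx}{(2 \pi)^d} = \sigma(\xi) ,
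\]
and
\[
 \int_{\R^d} \int_{\R^d} (W(x, \xi))^q \, \frac{dx \, d\xi}{(2 \pi)^d} \le \Tr S^q .
\]
\end{theorem}

Therefore, every relation between position and momentum densities which holds for classical distributions with a given bound on the $L^q$ norm also holds, with the same constant, for quantum states. Duality between Lieb--Thirring inequalities and Schatten norm estimates is standard (see~\cite{lp93}). The limit $q \to 1^+$ corresponds to the entropic uncertainty principle of~\cite{fl12}.

\medskip

Three more sections follow. In Preliminaries we define the energy levels and collect a few standard facts about traces. Section~\ref{sec:trace} contains the main new tool, a trace inequality for an arbitrary pair of bounded self-adjoint operators. The results stated above are derived in Section~\ref{sec:proofs}.

\medskip

We end the introduction with an informal account of the argument. Write $A = -V(x)$ and $B = T(-i \nabla)$, and cut off both operators from below at the \emph{same} level $s$:
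\[
 X_s = \max(A, s) - \max(B, s) .
\]
As $s$ runs over $\R$, the operator $X_s$ moves from $-H$ to $0$. Its derivative is bounded below by $-P_s$, where $P_s$ is the projection on states with kinetic energy at most $s$. Hence $\Tr (X_s)_+^3$ decreases at a rate not greater than $3 \Tr (P_s X_s^2)$. On the range of $P_s$ the truncated kinetic energy is constant, and so $X_s$ acts there as multiplication by $(A - s)_+$. It follows that $\Tr (P_s X_s^2)$ is the squared Hilbert--Schmidt norm of a function of position times a function of momentum, and for this norm the semiclassical formula is exact. Integration in $s$ gives~\eqref{eq:main}. Slicing the kinetic energy by the projections $P_s$ is familiar from the method of M.~Rumin~\cite{r11}. It is the simultaneous truncation of the potential that avoids any loss in the constant.

%
%                            ---------- o ----------
%

\section{Preliminaries}

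We write $x_+ = \max(x, 0)$ and $x_- = (-x)_+$, and $x_\pm^\gamma$ stands for $(x_\pm)^\gamma$. The same notation is used for self-adjoint operators. We agree that $\infty \cdot 0 = 0$. Hilbert spaces are complex and separable. The trace of a nonnegative operator and the Hilbert--Schmidt norm $\hs{\cdot}$ are allowed to be infinite. The Fourier transform is unitary: $\hat{u}(\xi) = (2 \pi)^{-d/2} \int e^{-i \xi \cdot x} u(x) dx$.

\subsection{Formal definition of the energy levels}
\label{subsec:def}

In order to treat Theorem~\ref{th2} and Proposition~\ref{prop:wall} together, we allow for a general transform in place of the Fourier transform. Let $(\Omega, dx)$ and $(\Xi, d\xi)$ be $\sigma$-finite measure spaces. Let $\U : L^2(\Omega) \to L^2(\Xi)$ be a unitary operator such that
\[
 \U u(\xi) = \int_\Omega K(x, \xi) u(x) dx , \qquad u \in L^1(\Omega) \cap L^2(\Omega) ,
\]
with a bounded measurable kernel $K$.

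\begin{definition}
\label{def:levels}
Let $T : \Xi \to (-\infty, \infty]$ and $V : \Omega \to (-\infty, \infty]$ be measurable. Set
\[
 \form(u) = \int_\Xi T(\xi) |\U u(\xi)|^2 d\xi + \int_\Omega V(x) |u(x)|^2 dx
\]
on the space $\domain$ of those $u \in L^2(\Omega)$ for which both integrals converge absolutely. The \emph{energy levels} are the numbers
\[
 E_n = \inf_{L} \, \max \{\form(u) : u \in L , \, \|u\| = 1\} \in [-\infty, \infty] ,
\]
where $L$ runs over the $n$-dimensional subspaces of $\domain$. When $\U$ is the Fourier transform, we speak of the energy levels of $T(-i \nabla) + V(x)$.
\end{definition}

Suppose that $\form$ is closed and bounded below, so that it defines a self-adjoint operator on the closure of $\domain$. By the min-max principle, $E_n$ are the eigenvalues of this operator below the essential spectrum, counted with multiplicity. If there are finitely many of them, they are followed by the bottom of the essential spectrum, repeated infinitely often.

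This is the situation in Theorem~\ref{th1} whenever the right-hand side of~\eqref{eq:lt} is finite. Indeed, in that case $(E - m - V)_+ \in L^{\gamma + d}(\R^d)$, and by the Sobolev inequality $V_-$ is infinitesimally form-bounded with respect to $H_0$. For the infinite square well, $\domain$ consists of functions in $H^{1/2}(\R)$ which vanish outside $(-a, a)$, and our definition agrees with the one in~\cite{kkm13}. The same applies to a single wall; see~\cite[Proposition~2.2]{kkm13} and the comment following it.

For bounded measurable functions $g$ on $\Omega$ and $h$ on $\Xi$, regarded as multiplication operators, we have
\begin{equation}
\label{eq:hs}
 \hs{g \, \U^* h \, \U}^2 = \int_\Xi \int_\Omega |g(x)|^2 |h(\xi)|^2 |K(x, \xi)|^2 dx \, d\xi .
\end{equation}
If $g$ and $h$ vanish outside sets of finite measure, this holds because $\bar{h} \, \U \bar{g}$ is the integral operator with kernel $\bar{h}(\xi) K(x, \xi) \bar{g}(x)$. The general case follows by monotone convergence.

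\subsection{Scaling}
\label{subsec:scaling}

The Hamiltonian~\eqref{eq:h} is equal to $\hbar c \bigl((-\Delta + \tilde{m}^2)^{1/2} + \tilde{V}(x)\bigr)$, with $\tilde{m} = m c / \hbar$ and $\tilde{V} = V / (\hbar c)$. The substitution $p = \hbar \xi$ shows that it is enough to study~\eqref{eq:lt} for $\hbar = c = 1$. We also note that for $h > 0$, the operators $T(-i h \nabla) + V(x)$ and $T(-i \nabla) + V(h x)$ are unitarily equivalent by a dilation.

\subsection{Traces and convexity}

For a bounded self-adjoint operator $X$, let $\mu_n(X)$ be the supremum of $\min \{\scalar{u, X u} : u \in L, \, \|u\| = 1\}$ over all $n$-dimensional subspaces $L$. By the min-max principle,
\begin{equation}
\label{eq:minmax}
 \Tr X_+^\gamma = \sum_{n = 1}^\infty (\mu_n(X))_+^\gamma , \qquad \gamma > 0 .
\end{equation}
Both sides are infinite when the essential spectrum of $X$ meets $(0, \infty)$. In particular, $X \le Y$ implies $\Tr X_+^\gamma \le \Tr Y_+^\gamma$.

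If $X$ is self-adjoint and bounded above, $u$ is a unit vector in its domain and $\gamma \ge 1$, then Jensen's inequality for the spectral measure gives
\begin{equation}
\label{eq:jensen}
 \scalar{u, X u}_+^\gamma \le \scalar{u, X_+^\gamma u} .
\end{equation}
Consequently, for every orthonormal family $u_j$ in the domain of $X$,
\begin{equation}
\label{eq:peierls}
 \sum_j \scalar{u_j, X u_j}_+^\gamma \le \Tr X_+^\gamma .
\end{equation}

\subsection{Raising the exponent}
\label{subsec:al}

For $0 < \gamma < \gamma'$ we have the beta integral
\begin{equation}
\label{eq:al}
 (E - \lambda)_+^{\gamma'} = \frac{\Gamma(\gamma' + 1)}{\Gamma(\gamma + 1) \Gamma(\gamma' - \gamma)} \int_{-\infty}^E (t - \lambda)_+^\gamma (E - t)^{\gamma' - \gamma - 1} dt .
\end{equation}
As observed in~\cite{al78}, it follows that if~\eqref{eq:main} holds for $f(\lambda) = (t - \lambda)_+^\gamma$ and all $t \le E$, then it holds for $f(\lambda) = (E - \lambda)_+^{\gamma'}$, with the same $T$ and $V$. Formula~\eqref{eq:al} with $\gamma = 3$ also shows that powers with exponent greater than $3$ are admissible. The function $e^{-\beta \lambda}$ corresponds to $\nu(dt) = (\beta^4 / 6) e^{-\beta t} dt$ in~\eqref{eq:adm}.

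%
%                            ---------- o ----------
%

\section{A trace inequality for two non-commuting operators}
\label{sec:trace}

\subsection{Bounded operators}

We begin with a single step of the deformation described in Introduction.

\begin{lemma}
\label{lem:step}
Let $X$ and $Y$ be bounded self-adjoint operators, $P$ an orthogonal projection and $\eps > 0$. If $X \le Y + \eps P$, then
\begin{equation}
\label{eq:step}
 \Tr X_+^3 \le \Tr Y_+^3 + 3 \eps \hs{X P}^2 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite. Then $Y_+$ and $P X = (X P)^*$ are compact.

First we show that $X$ has no essential spectrum in $(0, \infty)$. Otherwise there are $\lambda > 0$ and an orthonormal sequence $v_n$ with $X v_n - \lambda v_n \to 0$. By compactness, $Y_+ v_n \to 0$ and $P X v_n \to 0$, and the latter implies that $P v_n \to 0$. Therefore,
\[
 \lambda = \lim_{n \to \infty} \scalar{v_n, X v_n} \le \lim_{n \to \infty} \bigl(\scalar{v_n, Y_+ v_n} + \eps \|P v_n\|^2\bigr) = 0 ,
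\]
a contradiction.

Hence $\Tr X_+^3 = \sum_j \lambda_j^3$, where $\lambda_j$ are the positive eigenvalues of $X$. Let $u_j$ be the corresponding orthonormal eigenvectors. By assumption,
\[
 \lambda_j - \eps \|P u_j\|^2 \le \scalar{u_j, Y u_j} .
\]
Since $x_+^3$ is convex, we have $\lambda^3 \le (\lambda - y)_+^3 + 3 \lambda^2 y$ for $\lambda > 0$ and $y \in \R$. We take $\lambda = \lambda_j$ and $y = \eps \|P u_j\|^2$, and use the identity $\lambda_j P u_j = P X u_j$. This gives
\[
 \lambda_j^3 \le \scalar{u_j, Y u_j}_+^3 + 3 \eps \|P X u_j\|^2 .
\]
It remains to sum over $j$ and apply~\eqref{eq:peierls}.
\end{proof}

\begin{theorem}
\label{th:trace}
Let $A$ and $B$ be bounded self-adjoint operators, and let $P_s = \ind_{(-\infty, s]}(B)$. Then
\begin{equation}
\label{eq:trace}
 \Tr (A - B)_+^3 \le 3 \int_{-\infty}^\infty \hs{(A - s)_+ P_s}^2 \, ds .
\end{equation}
\end{theorem}

\begin{proof}
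The integrand is measurable: it is the sum of the right-continuous functions $\|(A - s)_+ P_s e_j\|^2$ over an orthonormal basis $e_j$.

Fix $\eps > 0$, and define $A_\eps = A - \eps$ and $B_\eps = \eps \lceil B / \eps \rceil$. The spectrum of $B_\eps$ is contained in $\eps \Z$, we have $B \le B_\eps \le B + \eps$, and $P_s = \ind_{(-\infty, s]}(B_\eps)$ for $s \in \eps \Z$. For $s \in \eps \Z$ we let
\[
 X_s = (A_\eps - s)_+ - (B_\eps - s)_+ .
\]
Then $X_s = A_\eps - B_\eps$ when $s$ is sufficiently negative, and $X_s = 0$ when $s$ is sufficiently large. By the functional calculus, applied separately to $A_\eps$ and to $B_\eps$,
\begin{align*}
 (A_\eps - s)_+ - (A_\eps - s - \eps)_+ & \le \eps , \\
 (B_\eps - s)_+ - (B_\eps - s - \eps)_+ & = \eps (1 - P_s) , \\
 (B_\eps - s)_+ P_s & = 0 .
\end{align*}
The first two relations give $X_s \le X_{s + \eps} + \eps P_s$, and the third one gives $X_s P_s = (A - s - \eps)_+ P_s$. By Lemma~\ref{lem:step},
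\[
 \Tr (X_s)_+^3 \le \Tr (X_{s + \eps})_+^3 + 3 \eps \hs{(A - s - \eps)_+ P_s}^2 .
\]
Let $t \in [s, s + \eps]$. Then $P_s = P_t P_s$, and $(A - s - \eps)_+ = R \, (A - t)_+$, where $R$ is a function of $A$ with $0 \le R \le 1$. It follows that $\hs{(A - s - \eps)_+ P_s} \le \hs{(A - t)_+ P_t}$, and so
\[
 \Tr (X_s)_+^3 \le \Tr (X_{s + \eps})_+^3 + 3 \int_s^{s + \eps} \hs{(A - t)_+ P_t}^2 \, dt .
\]
We apply this inequality finitely many times. Since $A - B - 2 \eps \le A_\eps - B_\eps$, we obtain
\[
 \Tr (A - B - 2 \eps)_+^3 \le \Tr (A_\eps - B_\eps)_+^3 \le 3 \int_{-\infty}^\infty \hs{(A - t)_+ P_t}^2 \, dt .
\]
By~\eqref{eq:minmax} and monotone convergence, the left-hand side tends to $\Tr (A - B)_+^3$ as $\eps \to 0^+$.
\end{proof}

\subsection{Matrices}

The following consequence of Theorem~\ref{th:trace} is not used later. We include it because it explains the role of the exponent $3$.

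\begin{proposition}
\label{prop:matrix}
Let $A$ and $B$ be Hermitian matrices of the same size, with eigenvalues $a_i$, $b_j$ and orthonormal bases of eigenvectors $u_i$, $v_j$. Let $I$ be the smallest interval containing all numbers $a_i - b_j$. For every real-valued $f \in C^4(\R)$ there is $\theta \in I$ such that
\begin{equation}
\label{eq:matrix}
 \sum_{i, j} f(a_i - b_j) |\scalar{u_i, v_j}|^2 - \Tr f(A - B) = \frac{f^{(4)}(\theta)}{24} \, \hs{A B - B A}^2 .
\end{equation}
In particular, the left-hand side is nonnegative for all $A$ and $B$ if and only if $f^{(4)} \ge 0$.
\end{proposition}

\begin{proof}
Denote the left-hand side by $D(f)$. We have $\sum_{i,j} a_i^k b_j^l |\scalar{u_i, v_j}|^2 = \Tr (A^k B^l)$. By cyclicity of the trace, $D$ vanishes on polynomials of degree at most three, and
\[
 D(x^4) = 2 \Tr (A^2 B^2) - 2 \Tr (A B A B) = \hs{A B - B A}^2 .
\]
The spectrum of $A - B$ is contained in $I$. Taylor's formula at the left endpoint of $I$ gives
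\[
 D(f) = \int_I f^{(4)}(t) \eta(t) dt , \qquad \text{where} \quad \eta(t) = \tfrac{1}{6} D\bigl((x - t)_+^3\bigr) .
\]
Observe that
\begin{equation}
\label{eq:cube}
 3 \int_{-\infty}^\infty (a - s)_+^2 \ind_{\{b \le s\}} \, ds = (a - b)_+^3 , \qquad a, b \in \R .
\end{equation}
Hence Theorem~\ref{th:trace}, applied to $A - t$ and $B$, states that $\eta(t) \ge 0$. The choice $f(x) = x^4$ yields $24 \int_I \eta(t) dt = \hs{A B - B A}^2$, and~\eqref{eq:matrix} follows by the mean value theorem. For the last statement, note that there are non-commuting $A$ and $B$ for which $I$ lies in any prescribed open interval.
\end{proof}

For $f(x) = e^x$, nonnegativity of~\eqref{eq:matrix} is the Golden--Thompson inequality $\Tr e^{A - B} \le \Tr (e^A e^{-B})$. The condition $f^{(4)} \ge 0$ appears in O.~Hein\"avaara's comparison of the free and the classical convolution~\cite{h}, which corresponds to large matrices in random relative position. That result was a guide in formulating Theorem~\ref{th:trace}, although it is not used in the proof.

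%
%                            ---------- o ----------
%

\section{Proofs}
\label{sec:proofs}

\subsection{Upper bounds}

\begin{lemma}
\label{lem:main}
In the setting of Definition~\ref{def:levels}, for every admissible $f$,
\[
 \sum_{n = 1}^\infty f(E_n) \le \int_\Xi \int_\Omega f(T(\xi) + V(x)) |K(x, \xi)|^2 dx \, d\xi .
\]
\end{lemma}

\begin{proof}
Replacing $V$ by $V - t$ lowers all energy levels by $t$. Therefore, by~\eqref{eq:adm} and Tonelli's theorem, it suffices to consider $f(\lambda) = \lambda_-^3$.

For $M > 0$ let $\tau_M(y) = \max(-M, \min(y, M))$. Define $a(x) = \tau_M(-V(x))$ and $b(\xi) = \tau_M(T(\xi))$. Since $\tau_M$ is nondecreasing and has Lipschitz constant $1$,
\begin{equation}
\label{eq:clip}
 (a(x) - b(\xi))_+ \le (T(\xi) + V(x))_- .
\end{equation}
(If $V(x)$ or $T(\xi)$ is infinite, both sides vanish.) Let $A_M$ be the operator of multiplication by $a$, and let $B_M = \U^* b \, \U$. By Theorem~\ref{th:trace} and formulae~\eqref{eq:hs}, \eqref{eq:cube} and~\eqref{eq:clip},
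\begin{equation}
\label{eq:truncated}
\begin{aligned}
 \Tr (A_M - B_M)_+^3 & \le 3 \int_{-\infty}^\infty \int_\Xi \int_\Omega (a(x) - s)_+^2 \ind_{\{b(\xi) \le s\}} |K(x, \xi)|^2 dx \, d\xi \, ds \\
 & \le \int_\Xi \int_\Omega (T(\xi) + V(x))_-^3 |K(x, \xi)|^2 dx \, d\xi .
\end{aligned}
\end{equation}

Let $L$ be an $n$-dimensional subspace of $\domain$. By dominated convergence, $\scalar{u, (A_M - B_M) u} \to -\form(u)$ as $M \to \infty$ for every $u \in L$. These are quadratic forms on a finite-dimensional space, so the convergence is uniform on the unit sphere of $L$. It follows that
\[
 \liminf_{M \to \infty} \mu_n(A_M - B_M) \ge -E_n .
\]
By~\eqref{eq:minmax} and Fatou's lemma, $\sum_n (E_n)_-^3 \le \liminf_{M \to \infty} \Tr (A_M - B_M)_+^3$. Together with~\eqref{eq:truncated}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Apply Lemma~\ref{lem:main} to the Fourier transform, for which $|K(x, \xi)|^2 = (2 \pi)^{-d}$.
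\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wall}]
We use the following result of~\cite{k11, kmr13}, stated in~\cite[Theorem~3.2]{kkm13}. The kernel $K(x, \mu) = (2 / \pi)^{1/2} F_\mu(x)$ defines a unitary operator on $L^2((0, \infty))$, which transforms the Hamiltonian with a single infinite wall into multiplication by $(\mu^2 + 1)^{1/2}$. The kernel is bounded, because $0 \le G_\mu \le \sin \vartheta_\mu$. The first bound is thus Lemma~\ref{lem:main} with $\Omega = \Xi = (0, \infty)$ and $T(\mu) = (\mu^2 + 1)^{1/2}$.

For the second one we take $\Omega = (-a, a)$, $\Xi = \{1, 2, \ldots\}$ with the counting measure, $T(j) = E_j^0$ and $K(x, j) = \Phi_j(x)$. The functions $\Phi_j$ form an orthonormal basis, and $|\Phi_j| \le 8 / \sqrt{a}$ by~\cite[Proposition~1.7]{kkm13}. If $V = v$ in $(-a, a)$, then $E_n = E_n^0 + v$, and the two sides are equal.
\end{proof}

\subsection{Optimality of the constant}

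The matching lower bound is the classical coherent state argument of~\cite{b72, l73}, which we recall for completeness.

\begin{lemma}
\label{lem:weyl}
Let $T \ge 0$ be continuous and polynomially bounded, with $T(\xi) \to \infty$ as $|\xi| \to \infty$, and let $\gamma \ge 1$. Suppose that
\begin{equation}
\label{eq:ltc}
 \sum_{n = 1}^\infty (E_n)_-^\gamma \le \frac{C}{(2 \pi)^d} \int_{\R^d} \int_{\R^d} (T(\xi) + V(x))_-^\gamma \, dx \, d\xi
\end{equation}
for all continuous, compactly supported $V$. Then $C \ge 1$.
\end{lemma}

\begin{proof}
Fix a continuous, compactly supported $V$ with $V(0) < -T(0)$. The double integral in~\eqref{eq:ltc} is then positive and finite; we denote it by $J$. Let $H_h = T(-i h \nabla) + V(x)$. By Subsection~\ref{subsec:scaling} and~\eqref{eq:ltc} for the potential $V(h x)$, we have $(2 \pi h)^d \Tr (H_h)_-^\gamma \le C J$.

Let $g$ be a Schwartz function with $\|g\|_{L^2(\R^d)} = 1$, and let $g_{y, \xi}(x) = h^{-d/4} g((x - y) / \sqrt{h}) e^{i \xi \cdot x / h}$. By Plancherel's theorem, $\iint |\scalar{g_{y, \xi}, u}|^2 dy \, d\xi = (2 \pi h)^d \|u\|^2$ for $u \in L^2(\R^d)$. This and~\eqref{eq:jensen} give
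\[
 (2 \pi h)^d \Tr (H_h)_-^\gamma = \iint \scalar{g_{y, \xi}, (H_h)_-^\gamma g_{y, \xi}} \, dy \, d\xi \ge \iint \scalar{g_{y, \xi}, H_h g_{y, \xi}}_-^\gamma \, dy \, d\xi .
\]
Furthermore,
\[
 \scalar{g_{y, \xi}, H_h g_{y, \xi}} = \int_{\R^d} T(\xi + \sqrt{h} \, \eta) |\hat{g}(\eta)|^2 d\eta + \int_{\R^d} V(y + \sqrt{h} \, z) |g(z)|^2 dz ,
\]
which tends to $T(\xi) + V(y)$ as $h \to 0^+$. By Fatou's lemma, $J \le C J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
By scaling, we may assume that $\hbar = c = 1$. The inequality is Theorem~\ref{th2} for $T(\xi) = (|\xi|^2 + m^2)^{1/2}$ and the admissible function $f(\lambda) = (E - \lambda)_+^\gamma$. The constant is optimal by Lemma~\ref{lem:weyl}.
\end{proof}

Formula~\eqref{eq:frac} and its optimality follow in the same way, with $T(\xi) = |\xi|^\alpha$. The constant there is equal to $(2 \pi)^{-d} \int_{\R^d} (1 - |\xi|^\alpha)_+^\gamma d\xi$.

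\subsection{Small exponents}

\begin{proof}[Proof of Proposition~\ref{prop:small}(a)]
By Subsection~\ref{subsec:al}, it is enough to find a counterexample with $E = 0$ for each $\gamma \in (5/2, 3)$. Suppose that for some such $\gamma$, formula~\eqref{eq:main} with $f(\lambda) = \lambda_-^\gamma$ holds for all bounded $V$. We test it on rapidly oscillating potentials, in three steps.

\emph{Step 1.}
Write $T = 1 - \kappa$, where $\kappa(\xi) = 1 / (1 + \xi^2)$, and let $Q = \kappa(-i \, d/dx)$. Fix $L, \delta > 0$. For $k = 1, 2, \ldots$ define
\[
 r_k(x) = \sign \sin(2 \pi k x / L) , \qquad V_k = -(1 - \delta + \delta r_k) \ind_{(0, L)} , \qquad H_k = 1 - Q + V_k .
\]
The function $-T(\xi) - V_k(x)$ is equal to $\kappa(\xi)$ for $x$ in one half of $(0, L)$, to $\kappa(\xi) - 2 \delta$ in the other half, and it is nonpositive outside $(0, L)$. Hence, by assumption,
\begin{equation}
\label{eq:ce1}
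 \Tr (H_k)_-^\gamma \le \frac{L}{2 \pi} \int_{-\infty}^\infty \frac{\kappa(\xi)^\gamma + (\kappa(\xi) - 2 \delta)_+^\gamma}{2} \, d\xi .
\end{equation}

\emph{Step 2.}
Let $e_j(x) = L^{-1/2} e^{2 \pi i j x / L} \ind_{(0, L)}(x)$ and $\kappa_j = \scalar{e_j, Q e_j}$ for $j \in \Z$. Fix $N \ge 1$. The Fourier series of $r_k$ on $(0, L)$ contains only those $e_j$ for which $j$ is an odd multiple of $k$, and $r_k^2 = 1$ almost everywhere. Therefore, if $k > 2 N$, the functions $e_j$ and $r_k e_j$ with $|j| \le N$ form an orthonormal family.

As $k \to \infty$, $r_k e_j$ converges weakly to $0$. The operator $Q \ind_{(0, L)}$ is compact by~\eqref{eq:hs}, so $Q (r_k e_j) \to 0$ in norm. On functions supported in $(0, L)$, the quadratic form of $-H_k$ agrees with that of $Q - \delta + \delta r_k$. Its matrix with respect to the pair $e_j$, $r_k e_j$ thus converges to
\[
 \begin{pmatrix} \kappa_j - \delta & \delta \\ \delta & -\delta \end{pmatrix} .
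\]
The larger eigenvalue of this matrix is $\Lambda(\kappa_j)$, where
\[
 \Lambda(y) = \frac{y + \sqrt{y^2 + 4 \delta^2}}{2} - \delta \ge 0 , \qquad y \ge 0 .
\]
We apply~\eqref{eq:peierls} to the corresponding unit linear combinations of $e_j$ and $r_k e_j$, one for each $j$. Letting $k \to \infty$ and then $N \to \infty$, we find that
\begin{equation}
\label{eq:ce2}
 \sum_{j \in \Z} \Lambda(\kappa_j)^\gamma \le \liminf_{k \to \infty} \Tr (H_k)_-^\gamma .
\end{equation}

\emph{Step 3.}
With $\chi = \ind_{(0, 1)}$, we have $\kappa_j = \int_\R \kappa((2 \pi j + \eta) / L) |\hat{\chi}(\eta)|^2 d\eta$. Since $\kappa$ is bounded and uniformly continuous, $\sup_j |\kappa_j - \kappa(2 \pi j / L)| \to 0$ as $L \to \infty$. We combine~\eqref{eq:ce1} and~\eqref{eq:ce2}, multiply by $2 \pi / L$ and let $L \to \infty$. Fatou's lemma gives
\begin{equation}
\label{eq:ce3}
 \int_{-\infty}^\infty \kappa(\xi)^\gamma \, \ph\Bigl(\frac{\delta}{\kappa(\xi)}\Bigr) d\xi \le 0 ,
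\end{equation}
where
\[
 \ph(t) = \left(\frac{1 + \sqrt{1 + 4 t^2}}{2} - t\right)^\gamma - \frac{1 + (1 - 2 t)_+^\gamma}{2} \, .
\]
The function $\ph$ is bounded on $(0, \infty)$. As $t \to 0^+$,
\begin{align*}
 \ph(t) & = \Bigl(1 - \gamma t + \gamma t^2 + \frac{\gamma (\gamma - 1)}{2} \, t^2\Bigr) - \bigl(1 - \gamma t + \gamma (\gamma - 1) t^2\bigr) + O(t^3) \\
 & = \frac{\gamma (3 - \gamma)}{2} \, t^2 + O(t^3) .
\end{align*}
In particular, $\ph(t) / t^2$ is bounded. Since $\gamma > 5/2$, the function $\kappa^{\gamma - 2}$ is integrable. We divide~\eqref{eq:ce3} by $\delta^2$ and let $\delta \to 0^+$. By dominated convergence,
\[
 \frac{\gamma (3 - \gamma)}{2} \int_{-\infty}^\infty \kappa(\xi)^{\gamma - 2} d\xi \le 0 ,
\]
which contradicts $\gamma < 3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}(b)]
Again by Subsection~\ref{subsec:al}, it suffices to treat $\gamma \in (1, 2)$ and $E = 0$. We use the solitary wave of T.~B.~Benjamin~\cite{b67}. The function $u(x) = 1 / (1 + x^2) = \int_0^\infty e^{-\xi} \cos(\xi x) d\xi$ satisfies
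\[
 \left(-\frac{d^2}{d x^2}\right)^{1/2} u(x) = \frac{1 - x^2}{(1 + x^2)^2} = 2 (u(x))^2 - u(x) .
\]
Thus $(-d^2 / dx^2)^{1/2} - 2 u(x)$ has the eigenvalue $-1$. The corresponding phase space integral is
\[
 J(\gamma) = \frac{1}{2 \pi} \int_\R \int_\R (2 u(x) - |\xi|)_+^\gamma \, dx \, d\xi = \frac{1}{\pi (\gamma + 1)} \int_\R (2 u(x))^{\gamma + 1} dx .
\]
Since $\int u^2 = \pi/2$ and $\int u^3 = 3 \pi / 8$, we have $J(1) = J(2) = 1$. The first expression shows that $J$ is strictly convex, and so $J(\gamma) < 1$ for $\gamma \in (1, 2)$.

Now let $V(x) = -2 \lambda u(\lambda x)$ with $\lambda > 0$. From $|\xi| \le (\xi^2 + m^2)^{1/2} \le |\xi| + m$ we see that $E_1 \le m - \lambda$, and that the right-hand side of~\eqref{eq:lt} with $C = 1$ is at most $\lambda^\gamma J(\gamma)$. For large $\lambda$ this is less than $(\lambda - m)^\gamma$.
\end{proof}

\subsection{Phase space densities}

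\begin{proof}[Proof of Theorem~\ref{th3}]
Let $\gamma = q / (q - 1) \ge 3$ and $N = (\Tr S^q)^{1/q}$. We denote by $\|\cdot\|_\gamma$ and $\|\cdot\|_q$ the Lebesgue norms with respect to $(2 \pi)^{-d} dx \, d\xi$. Let $\B$ be the space of bounded real Borel functions on $\R^d \times \R^d$, and let $\B_0$ be the subspace of functions $g(x, \xi) = a(x) + b(\xi)$. For such $g$ we set
\[
 \ell(g) = \int_{\R^d} a(x) \rho(x) dx + \int_{\R^d} b(\xi) \sigma(\xi) d\xi .
\]
Both $\rho$ and $\sigma$ have integral $1$, so $\ell$ is a well-defined linear functional on $\B_0$, and $\ell(1) = 1$. Let $X = a(x) + b(-i \nabla)$. By H\"older's inequality, \eqref{eq:peierls} and Theorem~\ref{th2} with $V = -a$ and $T = -b$,
\[
 \ell(g) = \sum_j p_j \scalar{u_j, X u_j} \le N (\Tr X_+^\gamma)^{1/\gamma} \le N \|g_+\|_\gamma .
\]
Applying this to $g - t$, we see that $\ell \le \omega$ on $\B_0$, where
\[
 \omega(g) = \inf_{t \in \R} \bigl(t + N \|(g - t)_+\|_\gamma\bigr) , \qquad g \in \B .
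\]
The phase space has infinite measure, and hence $\inf g \le \omega(g) \le \sup g$. Furthermore, $\omega$ is subadditive and positively homogeneous. By the Hahn--Banach theorem, $\ell$ extends to a linear functional on $\B$ such that $\ell \le \omega$.

Since $\ell(g) \le \sup g$, the extension is positive. The choice $t = 0$ shows that $|\ell(g)| \le N \|g\|_\gamma$. Therefore, there is $W \ge 0$ with $\|W\|_q \le N$ such that
\begin{equation}
\label{eq:w}
 \ell(g) = \iint g(x, \xi) W(x, \xi) \, \frac{dx \, d\xi}{(2 \pi)^d}
\end{equation}
for all $g \in \B$ with $\|g\|_\gamma < \infty$. Let $\chi_R$ be the indicator function of $\{|x| < R, \, |\xi| < R\}$. By positivity,
\[
 0 \le \ell(1 - \chi_R) \le \int_{|x| \ge R} \rho(x) dx + \int_{|\xi| \ge R} \sigma(\xi) d\xi ,
\]
and the right-hand side tends to $0$ as $R \to \infty$. Thus $\ell(g \chi_R) \to \ell(g)$ for every $g \in \B$. By monotone convergence, \eqref{eq:w} holds for all nonnegative $g \in \B$. Taking $g = a(x)$ and $g = b(\xi)$, we conclude that the marginals of $W$ are $\rho$ and $\sigma$.
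\end{proof}

%
%                            ---------- o ----------
%

\end{document}
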